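\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\LL}{\mathbb L}
\newcommand{\mc}{\mathcal}
\newcommand{\To}{\longrightarrow}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Eq}{Eq}

\begin{document}

\title{Duality for the syntomic cohomology of regular schemes}
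\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove arithmetic duality for the syntomic complexes, or $p$-adic \'etale Tate twists, of every regular scheme which is proper and flat over $\Z$ or $\Z_p$. The theorem holds in all weights, and nothing is assumed about the fibre at $p$. The base may also be any complete Noetherian local ring with finite residue field, so that we obtain a duality for mixed characteristic regular local rings of any dimension and ramification. Using a finite generation theorem of Dundas and Morrow, we first show that topological Hochschild homology, modulo $p$ and a B\"okstedt class, is assembled from mutually dual perfect complexes. We then use the finiteness of the Frobenius to carry Grothendieck duality over to syntomic cohomology.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Our purpose is to extend the duality theorems of Tate and Artin--Verdier to all regular, proper arithmetic schemes, with $p$-torsion coefficients and without inverting $p$. To our knowledge, in dimension greater than two and in the intermediate weights, such theorems have until now required the fibre at $p$ to be smooth, semistable, or similarly restricted.

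Fix a prime $p$ and an integer $n\ge1$, and put $\Lambda=\Z/p^n$. The coefficients are the syntomic complexes $\Lambda(i)$, $i\in\Z$, of \cite{BMS,BL}. They are complexes of \'etale sheaves which restrict to $\mu_{p^n}^{\otimes i}$ away from $p$; also $\Lambda(0)=\Lambda$, and $\Lambda(1)$ computes the flat cohomology of $\mu_{p^n}$. On a regular scheme flat over $\Z$ they have a classical description, due to B.~Bhatt and A.~Mathew \cite[Thm.~1.8]{BM}. Namely, for $i\ge0$ one takes $\tau^{\le i}Rj_*\mu_{p^n}^{\otimes i}$, where $j$ is the inclusion of the locus $p\neq0$, and retains in degree $i$ only the subsheaf generated by symbols of units.

Most of the paper takes place under the following hypothesis:

\begin{definition}\label{def_adm}
Let $A$ be a complete Noetherian local ring with finite residue field of characteristic $p$. An $A$-scheme $X$ is \emph{admissible} if it is regular, connected, proper over $A$, and flat over $\Z$. We write $d$ for its Krull dimension and $Z\subseteq X$ for the fibre over the closed point of $\Spec A$.
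\end{definition}

There are two basic examples. The first is a regular proper model of a variety over a $p$-adic field; its special fibre may be non-reduced and badly singular. The second is the spectrum of a complete regular local ring of mixed characteristic with finite residue field. Our main result covers both:

\begin{theorem}[see Thm.~\ref{thm_local}]\label{intro_local}
Let $X$ be an admissible $A$-scheme. Then $H^{2d+1}_Z(X,\Lambda(d))\cong\Lambda$, and the cup product induces isomorphisms
\[H^a(X,\Lambda(i))\xrightarrow{\ \sim\ }\Hom\big(H_Z^{2d+1-a}(X,\Lambda(d-i)),\Lambda\big)\]
for all $a,i\in\Z$. If $A=\Z_p$ then these groups are finite.
\end{theorem}

When $d=1$ this is Tate's local duality together with its flat refinement, and in dimension two there are closely related theorems of S.~Saito \cite{Saito86,Saito89}. The closest earlier result in higher dimension is that of K.~Sato \cite[\S10]{Sato}, who proved the theorem for semistable families over $p$-adic integer rings, using Tate twists modelled on those of P.~Schneider \cite{Schneider}. The smooth case over $\Z_p$ also results from the duality theorem of Bhatt and J.~Lurie for $F$-gauges \cite[Ch.~6]{Bhatt} and the Poincar\'e duality of L.~Tang \cite{Tang}. For the extreme weights, T.~Geisser \cite{Geisser} proved a very general duality in terms of cycle complexes.

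Theorem \ref{intro_local} shows that every regular model determines self-dual integrality conditions in the cohomology of its generic fibre:

\begin{corollary}[see Corol.~\ref{cor_orth}]
Let $X$ be an admissible $\Z_p$-scheme. Then the images of $H^a(X,\Lambda(i))$ and $H^{2d-a}(X,\Lambda(d-i))$ in the \'etale cohomology of $X_{\Q_p}$ are exact annihilators of one another.
\end{corollary}

Next we pass to schemes over the integers. Below, $\widehat H^*_c$ is \'etale cohomology modified at the real place, as in Artin--Verdier duality. It is ordinary \'etale cohomology when $p$ is odd.

\begin{theorem}[see Thm.~\ref{thm_global}]\label{intro_global}
Let $X$ be a regular, connected, $d$-dimensional scheme which is proper and flat over $\Z$. Then, for all $a,i\in\Z$, the cup product
\[H^a(X,\Lambda(i))\times\widehat H_c^{2d+1-a}(X,\Lambda(d-i))\To\widehat H_c^{2d+1}(X,\Lambda(d))\cong\Lambda\]
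is a perfect pairing of finite groups.
\end{theorem}

This too was proved by Sato under the assumption of semistable reduction at $p$. For arbitrary regular $X$, Artin--Verdier duality is one of the conjectures on which M.~Flach and B.~Morin base their Weil-\'etale cohomology \cite{FM}. They formulate it with Bloch's cycle complexes. What we prove is its syntomic form; we do not compare the two kinds of coefficients.

Lemma \ref{lem_Y}(ii) uses a finite generation theorem of B.~Dundas and M.~Morrow \cite{DM}. They showed that, when the Frobenius is finite, topological Hochschild homology modulo $p$ consists of coherent sheaves, and that coherence survives the Frobenius-twisted constructions leading towards $\TC$. They could thus transport Grothendieck's finiteness and formal functions theorems to these theories. We transport Grothendieck's duality theorem. For this, coherence has to be sharpened as follows, where $\theta$ is the polynomial generator of $\pi_*(\THH(\Z)/p)$:

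\begin{theorem}[see Thm.~\ref{thm_Q} \& Prop.~\ref{prop_Qperfect}]
Let $X$ be admissible, $Y=X\otimes\Fp$, and $w=d+p-1$. Let $Q_m[2m]$ be the graded pieces of the motivic filtration on $\THH(\mc O_X)/(p,\theta)$. Then the $Q_m$ are perfect complexes on $Y$, they vanish unless $0\le m\le w$, and the products $Q_m\otimes Q_{w-m}\to Q_w$ are perfect pairings. If moreover $H_Z^{2d+1}(X,\Fp(d))\ne0$, as is always the case by Proposition \ref{prop_trace}, then $Q_w[d]$ is the dualising sheaf of $Y$.
\end{theorem}

Syntomic cohomology modulo $(p,v_1)$ is glued from finitely many of the $Q_m$, and so inherits a duality. The idea of reducing modulo $v_1$ and cutting the result into pieces is that of Bhatt and Lurie for $\Z_p$ \cite[Ch.~6]{Bhatt}. The passage from Serre duality through a Cartier operator goes back to J.~Milne \cite{Milne76}. The theorem of Bhatt and Mathew that regular rings are F-smooth is also an essential input. What frees us from hypotheses on $Y$ is that we never compute the Cartier operator. A non-zero functional fixed by it is automatically non-degenerate (Proposition \ref{prop_frob}), and such a functional can be obtained from the generic fibre.

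\subsection*{Notation, etc.}
For a scheme $X$ we write $\iota:Y=X\otimes\Fp\to X$ and $j:U=X[1/p]\to X$ for the inclusions. The absolute Frobenius of $Y$ is $\Fr$, and $Y$ is \emph{F-finite} if $\Fr$ is a finite morphism. Complexes are indexed cohomologically, and weights appear as subscripts. The dual of an $\Fp$-vector space $M$ is $M^*$.

\section{Review of syntomic and \'etale cohomology}

This section lists the results which we shall quote.

\subsection{Syntomic complexes}\label{ss_syn}
The complexes $\Lambda(i)$ are the reductions modulo $p^n$ of the $\Z_p(i)$, and form a graded commutative algebra, contravariant in $X$. They have the following properties:
\begin{itemize}
\item[(S1)] $j^*\Lambda(i)=\mu_{p^n}^{\otimes i}$, while $\iota^*\Lambda(i)$ is the syntomic complex of the $p$-adic completion of $X$. The latter vanishes for $i<0$ \cite[\S8.4]{BL}, \cite[\S1.1]{BM}.
\item[(S2)] There is a class $v_1\in H^0(\Z,\Fp(p-1))$ such that the map of algebras $\bigoplus_i\Fp(i)\to\bigoplus_iRj_*\mu_p^{\otimes i}$ is the localisation at $v_1$ \cite[Constr.~2.7 \& \S5]{BM}.
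\item[(S3)] If $R$ is $p$-complete then $R\Gamma(R,\Fp(i))$ lies in degrees $\le i+1$. If $(R,J)$ is a Henselian pair with $R$ and $R/J$ both $p$-complete, then the fibre of $R\Gamma(R,\Fp(i))\to R\Gamma(R/J,\Fp(i))$ lies in degrees $\le i$ \cite[Thms.~5.1 \& 5.2]{AMMN}.
\item[(S4)] On a regular $\Fp$-scheme, $\Fp(i)=\Omega^i_{\log}[-i]$ \cite[Ex.~1.3]{BM}.
\end{itemize}

\subsection{Prismatic sheaves modulo $p$}\label{ss_prism}
Let $X$ be regular, Noetherian, and flat over $\Z$. We use the $p$-torsion-free quasisyntomic site of its $p$-adic completion, which has a basis of quasiregular semiperfectoid rings $S$ \cite[\S4]{BMS}. Let $\nu$ be the projection to the Zariski site of $Y$. For a complex of sheaves $\mc U$ and a closed subset $Z\subseteq Y$ we put
\[H^a(\mc U)=H^a(Y,R\nu_*\mc U),\qquad H^a_Z(\mc U)=H^a_Z(Y,R\nu_*\mc U),\]
and we call $\mc U$ \emph{acyclic} if $R\nu_*\mc U=0$. The sheaves used below have no higher cohomology on the rings $S$. So their cohomology on an affine open is computed by the \v Cech complex of one cover, and $R\nu_*$ commutes with filtered colimits of them.

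Let $(\Delta_S,I)$ be the initial prism of $S$. The next three facts may be found in \cite[\S2]{BM} and \cite[\S\S12--13]{BS}.
\begin{itemize}
\item[(P1)] The graded ring $\mc P=\bigoplus_{i\in\Z}\Delta_S\{i\}/p$ has a multiplicative, decreasing Nygaard filtration $N^m\mc P$, with $N^m\mc P=\mc P$ for $m\le0$. There are multiplicative identifications
\[N^m\mc P_i/N^{m+1}\mc P_i=\mc K_m:=\pi_{2m}(\THH(S)/p).\]
In particular $\mc K_0=S/p$. The odd homotopy groups of $\THH(S)/p$ vanish.
\item[(P2)] Put $\mc R=\bigoplus_iN^i\mc P_i$. The inclusion and the divided Frobenius are maps of graded rings $\can,\varphi:\mc R\to\mc P$, whose homotopy equaliser is $\bigoplus_i\Fp(i)$. In weight $0$ the map $\varphi$ is the $p^{\rm th}$ power, and $\varphi(N^{i+1}\mc P_i)\subseteq I\mc P_i$ for all $i$.
\item[(P3)] The class $v_1$ lies in $N^p\mc P_{p-1}$. It is fixed by $\varphi$, and is a non-zero-divisor generating the ideal $I\mc P$. Put $\mc T=\mc P/v_1$, and let $\theta\in\mc K_p$ be the image of $v_1$. Then $\varphi$ induces an injection of graded rings $\mc K\to\mc T$ which identifies $\mc T$ with $\mc K[\theta^{-1}]$.
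\end{itemize}
The injectivity in (P3) holds because $\mc K_i$ is a step of the conjugate filtration, whose graded pieces are flat over $S/p$. We always regard $\mc K$ as a subring of $\mc T$. Regularity enters through the theorem that regular rings are F-smooth \cite[Def.~1.7 \& Thm.~4.15]{BM}, which gives:
\begin{itemize}
\item[(P4)] Let $\Spec R\subseteq X$ be an affine open. Then $R\Gamma(R_p^\wedge,\mc T_i/\mc K_i)$ has Tor-amplitude in degrees $\ge i+1$ over $R/p$, and $R\varprojlim_mR\Gamma(R_p^\wedge,N^m\mc P_i)=0$.
\end{itemize}

Given ring homomorphisms $u,u':\mc U\to\mc V$, let $\Eq(u,u')$ be the complex $\mc U\xrightarrow{u-u'}\mc V$ in degrees $0$ and $1$. Make it a dg algebra by letting $\mc U$ act on $\mc V$ through $u$ on the left and through $u'$ on the right. This is the usual model of the homotopy equaliser. The element $v_1$ is a central non-zero-divisor in $\Eq(\can,\varphi)$, and we set
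\[\mc M=\Eq(\can,\varphi),\qquad\mc D=\mc M[v_1^{-1}]/\mc M.\]
By (S1), (S2), and (P2), there are identifications, compatible with cup products,
\begin{equation}\label{eq_compare}
H^a_Z(Y,\iota^*\Fp(i))=H_Z^a(\mc M_i),\qquad H^{a+1}_Z(X,\Fp(i))=H^a_Z(\mc D_i)
\end{equation}
for every closed subset $Z\subseteq Y$.

\subsection{\'Etale cohomology away from $p$}
We need two standard facts.
\begin{itemize}
\item[(E1)] Let $g:V\to V'$ be a separated, finite type, generically smooth morphism of connected, regular, Noetherian $\Z[1/p]$-schemes, whose generic fibre is non-empty of dimension $r$. Then $g^!\Lambda\cong\Lambda(r)[2r]$.
\item[(E2)] Let $V$ be a connected, smooth, proper $\Q_p$-scheme of dimension $d-1$. The trace and the invariant map give $H^{2d}(V,\Lambda(d))\cong\Lambda$, and the cup product into this group is perfect.
\end{itemize}
For (E1), embed $V$ locally in an affine space over $V'$. Absolute purity \cite{Fujiwara} then shows that $g^!\Lambda[-2r]$ is a local system of rank one. It equals $\Lambda(r)$ on the smooth locus, and hence everywhere since $V$ is normal. Fact (E2) combines Poincar\'e duality with Tate's local duality.

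\section{Preliminaries on F-finiteness and pairings}

From here until the end of Section \ref{sec_local}, $X$ is an admissible $A$-scheme.

\subsection{F-finiteness and coherent duality}
We begin with the geometry of $Y$. Although $Y$ need not be of finite type over a field, the theorem of Dundas and Morrow controls its cotangent complex.

\begin{lemma}\label{lem_Y}
\begin{enumerate}
\item $Y$ is connected, Gorenstein, and F-finite. Its closed points have finite residue fields and local rings of dimension $d-1$.
\item $\LL_{Y/\Fp}$ is a perfect complex. Let $x$ be a closed point, $k$ its residue field, and $\mathfrak n$ the maximal ideal of $\mc O_{X,x}$. Then
\[\LL_{Y/\Fp}\otimes^Lk\simeq[\,k\xrightarrow{\,p\,}\mathfrak n/\mathfrak n^2\,],\]
in degrees $-1$ and $0$.
\item $Y_{\rm red}$ has a dense open subscheme which is regular and on which $\Omega^d=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
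(i): Since $A$ is Henselian, $Z$ is connected. Every non-empty closed subset of $X$ meets $Z$, so $Y$ is connected and the closed points of $X$ lie in $Z$. The dimension formula over the universally catenary ring $A$ shows that their local rings on $X$ all have dimension $d$. Finally, $Y$ is a Cartier divisor in a regular scheme, and is of finite type over a power series ring over a finite field.

(ii): As $\LL_{k/\Fp}=0$, the fibre in question is $\LL_{k/\mc O_{Y,x}}[-1]$. The transitivity triangle for $\mc O_{X,x}\to\mc O_{Y,x}\to k$ gives the stated formula. The cotangent complex of a Noetherian, F-finite $\Fp$-algebra has finitely generated homology \cite[Thm.~3.6]{DM}. Having bounded fibres at all closed points, $\LL_{Y/\Fp}$ is therefore perfect.

(iii): By Kunz \cite[\S2]{Kunz}, $Y$ is excellent and $[k(\xi):k(\xi)^p]=p^{d-1}$ at each generic point $\xi$. So on the regular locus of $Y_{\rm red}$ the sheaf $\Omega^1$ is locally free of rank $d-1$.
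\end{proof}

Next combine Grothendieck duality for $Y\to\Spec A/p$ with local duality over $A/p$ \cite{RD}. Since the residue field is finite, the Matlis dual of an $A/p$-module supported at the closed point is its $\Fp$-linear dual. Using Lemma \ref{lem_Y}(i), we obtain an invertible sheaf $\omega$ on $Y$ and a functional $t:H_Z^{d-1}(Y,\omega)\to\Fp$ which induce isomorphisms
\begin{equation}\label{eq_serre}
\Ext^a_Y(G,\omega)\xrightarrow{\ \sim\ }H_Z^{d-1-a}(Y,G)^*\qquad(G\in D^b_{\rm coh}(Y)).
\end{equation}
The following proposition recognises the pair $(\omega,t)$ by means of the Frobenius.

\begin{proposition}\label{prop_frob}
Let $L$ be an invertible sheaf on $Y$ and $c:\Fr_*L\to L$ an $\mc O_Y$-linear map. Suppose that $\tau:H^{d-1}_Z(Y,L)\to\Fp$ is a non-zero functional satisfying $\tau\circ c=\tau$. Then there is an isomorphism $\psi:L\to\omega$ such that $\tau=t\circ\psi$.
\end{proposition}
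\begin{proof}
The functor $\Fr_*$ preserves coherence, by F-finiteness, and it does not change $H_Z^{d-1}$. So \eqref{eq_serre} provides a map $\kappa:\Fr_*\omega\to\omega$ with $t\circ\kappa=t$, and shows that composing with $\kappa$ gives a bijection $\Hom(G,\omega)\to\Hom(\Fr_*G,\omega)$ for every coherent $G$. In other words, $\kappa$ identifies $\omega$ with $\mc Hom(\Fr_*\mc O_Y,\omega)$. Consequently, on any open subset of $Y$, each linear map $\Fr_*\omega\to\omega$ has the form $\kappa(u\cdot-)$ for a unique function $u$.

By \eqref{eq_serre} there is a unique $\psi:L\to\omega$ with $\tau=t\circ\psi$, and $\psi\ne0$. The maps $\psi\circ c$ and $\kappa\circ\Fr_*\psi$ correspond to the functionals $\tau\circ c$ and $\tau$, so they are equal. Locally identify $L$ with $\omega$, so that $\psi$ is multiplication by a function $f$ and $c=\kappa(u\cdot-)$. The equality reads $\kappa(f^pu\cdot-)=\kappa(f\cdot-)$, whence
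\[f=uf^p.\]
Therefore in each local ring $f$ is either a unit or zero. Both conditions are open, $Y$ is connected, and $\psi\ne0$; so $\psi$ is an isomorphism.
\end{proof}

\subsection{Pairings}
Let $\mc U\otimes\mc V\to\mc W$ be a map of bounded complexes of sheaves of $\Fp$-vector spaces on the site of \S\ref{ss_prism}, and let a functional $H^N_Z(\mc W)\to\Fp$ be given. We say that the pairing is \emph{perfect} if the resulting maps
\[H^a(\mc U)\to H_Z^{N-a}(\mc V)^*,\qquad H^a(\mc V)\to H_Z^{N-a}(\mc U)^*\]
are bijective for all $a$.

\begin{lemma}\label{lem_five}
Let $0\to\mc U'\to\mc U\to\mc U''\to0$ and $0\to\mc V''\to\mc V\to\mc V'\to0$ be exact, and suppose that the pairing kills $\mc U'\otimes\mc V''$. If the induced pairings $\mc U'\otimes\mc V'\to\mc W$ and $\mc U''\otimes\mc V''\to\mc W$ are perfect, then so is $\mc U\otimes\mc V\to\mc W$.
\end{lemma}
\begin{proof}
Cup products commute with connecting homomorphisms up to sign, so the five lemma applies.
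\end{proof}

\section{Self-duality of $\THH$ modulo $(p,\theta)$}

By (P3), $\theta$ is a non-zero-divisor in $\mc K$. The goal of this section is to describe the graded ring $\mc Q=\mc K/\theta$, or rather the complexes of $\mc O_Y$-modules
\[Q_m=R\nu_*\mc Q_m.\]
As in \cite{DM}, B\"okstedt's calculation of $\THH(\Z)$ reduces the problem to the cotangent complex.

Put $\mc E_m=\pi_{2m}(\HH(S/\Z)/p)$. The odd homotopy groups of $\HH(S/\Z)/p$ vanish, and there are multiplicative equivalences $R\nu_*\mc E_m\simeq(\bigwedge^m\LL_{Y/\Fp})[-m]$, where the exterior powers are derived \cite[Thm.~3.1 \& \S5]{BMS}.

\begin{lemma}\label{lem_bok}
The map $\THH\to\HH$ induces a homomorphism of graded rings $\mc Q\to\mc E$, and there is a natural exact sequence of graded $\mc Q$-modules which in weight $m$ reads
\[0\To\mc Q_m\To\mc E_m\xrightarrow{\ \partial\ }\mc E_{m-p}\To0.\]
\end{lemma}
\begin{proof}
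The ring $\pi_*(\THH(\Z)/p)$ is the tensor product of an exterior algebra on a class of degree $2p-1$ with the polynomial algebra on $\theta$ (cf.~\cite[Constr.~2.4]{BM}). So the Postnikov filtration of $\THH(\Z)/(p,\theta)$ is a cofibre sequence of $\THH(\Z)$-modules
\[\Fp[2p-1]\To\THH(\Z)/(p,\theta)\To\Fp.\]
Apply $\THH(S)\otimes_{\THH(\Z)}-$ to obtain a cofibre sequence of $\THH(S)$-modules
\[(\HH(S/\Z)/p)[2p-1]\To\THH(S)/(p,\theta)\To\HH(S/\Z)/p.\]
The last two terms have homotopy only in even degrees. The long exact sequence therefore breaks up as claimed.
\end{proof}

From now on we put $w=d+p-1$.

\begin{theorem}\label{thm_Q}
\begin{enumerate}
\item Each $Q_m$ is a perfect complex lying in degrees $\le d$, and $Q_m=0$ unless $0\le m\le w$.
\item $Q_w=L[-d]$ for an invertible sheaf $L$ on $Y$.
\item Multiplication induces equivalences $Q_m\to R\mc Hom(Q_{w-m},Q_w)$ for all $m$.
\end{enumerate}
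\end{theorem}
\begin{proof}
The $Q_m$ are perfect by Lemmas \ref{lem_Y}(ii) and \ref{lem_bok}. The other assertions may therefore be checked on the fibre at a closed point $x$, for which we use the notation of Lemma \ref{lem_Y}(ii). Consider the bigraded $k$-algebras
\[\bar Q^a_m=H^a(Q_m\otimes^Lk),\qquad\bar E^a_m=H^a(R\nu_*\mc E_m\otimes^Lk).\]
They fit into a long exact sequence of $\bar Q$-modules
\[\cdots\To\bar E^{a-1}_{m-p}\xrightarrow{\ \delta\ }\bar Q^a_m\To\bar E^a_m\xrightarrow{\ \partial\ }\bar E^a_{m-p}\To\cdots\]
We must show that $\bar Q$ is a Poincar\'e duality algebra whose top class has degree $d$ and weight $w$. There are two cases.

Suppose first that $p\notin\mathfrak n^2$. Then $\bar E=\bigwedge V$, where $V=\mathfrak n/(p,\mathfrak n^2)$ has dimension $d-1$ and lies in degree $1$ and weight $1$. Since $\bar E^a_m$ vanishes unless $a=m$, we have $\partial=0$. Hence the part of $\bar Q$ with $m=a$ is a subalgebra isomorphic to $\bigwedge V$. The remaining part has $m=a+p-1$, and is free of rank one over this subalgebra on the class $\lambda=\delta(1)$, of degree $1$ and weight $p$. Thus $\bar Q=\bigwedge(V\oplus k\lambda)$, which has the required form.

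Suppose next that $p\in\mathfrak n^2$. Then
\[\bar E=\textstyle\bigwedge V\otimes\Gamma,\]
where $V=\mathfrak n/\mathfrak n^2$ has dimension $d$, and $\Gamma=\bigoplus_{m\ge0}k\gamma_m$ is a divided power algebra with $\gamma_m$ in degree $0$ and weight $m$. The map $\bar Q_1\to\bar E_1$ is onto, because $\bar E_{1-p}=0$. So $\partial$ is $\bigwedge V$-linear. The exact sequence
\[0\To\mc Q_m\xrightarrow{\theta^{-1}}\mc T_{m-p}/\mc K_{m-p}\xrightarrow{\ \theta\ }\mc T_m/\mc K_m\To0\]
and (P4) show that $\bar Q^0_m=0$ for $m\ge p$. Hence $\partial\gamma_m$ is a non-zero multiple of $\gamma_{m-p}$ for $m\ge p$, while $\partial\gamma_m=0$ for $m<p$. It follows that $\partial$ is surjective and that
\[\bar Q=\ker\partial=\textstyle\bigwedge V\otimes k[\gamma_1]/(\gamma_1^p).\]
This is again a Poincar\'e duality algebra with top class of degree $d$ and weight $d+p-1$.
\end{proof}

\section{Duality modulo $v_1$ and modulo $p$}

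In this section we show that any non-zero functional on $H_Z^{2d+1}(X,\Fp(d))$ gives rise to a duality modulo $p$. The existence of such a functional is proved in Section \ref{sec_local}.

\subsection{Two filtrations on Hodge--Tate cohomology}
Define multiplicative, decreasing, $\Z$-indexed filtrations on $\mc T$ by
\[F^r\mc T_i=\text{image of }N^{i+r}\mc P_i,\qquad G^r\mc T_i=\theta^r\mc K_{i-rp}.\]
Up to reindexing, the first is the twisted Nygaard filtration of \cite[Constr.~3.3]{BM}. Put $\mc F=F^0\mc T$, and note that $\mc K=G^0\mc T$.

\begin{lemma}\label{lem_filt}
\begin{enumerate}
\item There are multiplicative identifications $\operatorname{gr}^r_F\mc T_i=\mc Q_{i+r}$ and $\operatorname{gr}^r_G\mc T_i=\mc Q_{i-rp}$.
\item $F^r\mc T_i$ is acyclic if $i+r>w$, and equals $\mc T_i$ if $i+r\le0$.
\item $G^r\mc T_i$ is zero if $rp>i$, and $\mc T_i/G^r\mc T_i$ is acyclic if $i-rp+p>w$.
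\end{enumerate}
\end{lemma}
\begin{proof}
The image of $v_1$ in the associated graded ring of the Nygaard filtration is the non-zero-divisor $\theta$. Therefore
\begin{equation}\label{eq_strict}
N^m\mc P\cap v_1\mc P=v_1N^{m-p}\mc P\qquad(m\in\Z),
\end{equation}
and so $F^r\mc T_i=N^{i+r}\mc P_i/v_1N^{i+r-p}\mc P_{i-p+1}$. This gives (i) for $F$; for $G$ it is clear.

By (P4) the derived limit over $r$ of the cohomology of $F^r\mc T_i$ vanishes on each affine open. By Theorem \ref{thm_Q}(i) the transition maps are equivalences once $i+r>w$. This proves (ii). Part (iii) follows from Theorem \ref{thm_Q}(i) and the equality $\mc T=\mc K[\theta^{-1}]$.
\end{proof}

Thus $\mc F$ and $\mc K$ are subrings of $\mc T$, each with a surjection $y\mapsto\bar y$ onto $\mc Q$. Each of them embeds in
\[\mc B=\mc Q\times\mc T\]
by $y\mapsto(\bar y,y)$. Let $u,u':\mc F\times\mc K\to\mc B$ be the two projections followed by these embeddings, and set $\mc C=\Eq(u,u')$.

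\begin{lemma}\label{lem_C}
There is a quasi-isomorphism of graded dg algebras $\mc M/v_1\to\mc C$. Moreover:
\begin{enumerate}
\item $\mc C_i$ is acyclic for $i>w$, and $\mc D_i$ is acyclic for $i>d$.
\item Multiplication by $v_1^{-1}$ induces an equivalence $R\nu_*\mc C_w\simeq R\nu_*\mc D_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define the map by $y\mapsto(\can(y),\varphi(y))$ in degree $0$ and by $z\mapsto(0,z)$ in degree $1$. It respects differentials and products. The sheaves $\mc F_i$ and $\mc K_i$ are the quotients of $N^i\mc P_i$ by $v_1N^{i-p}\mc P_{i-p+1}$ and $N^{i+1}\mc P_i$ respectively. By \eqref{eq_strict} these two subsheaves intersect in $v_1\mc R_{i-p+1}$. Hence
\[0\To\mc R/v_1\To\mc F\times\mc K\To\mc Q\To0\]
is exact, where the last map is the difference of the two surjections. So our map is injective, with cokernel the contractible complex $\mc Q\xrightarrow{=}\mc Q$.

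For $i>w$ the sheaves $\mc F_i$, $\mc Q_i$, and $\mc T_i/\mc K_i$ are acyclic by Lemma \ref{lem_filt}, and hence so is $\mc C_i$. The complex $\mc D_i$ has an exhaustive increasing filtration with graded pieces $(\mc M/v_1)_{i+r(p-1)}$, for $r\ge1$. The remaining claims follow.
\end{proof}

\subsection{The duality theorems modulo $v_1$ and modulo $p$}
Suppose for the rest of the section that we are given a non-zero functional $\tau$ on
\[H^{2d+1}_Z(X,\Fp(d))=H_Z^{2d}(\mc D_d)=H_Z^{2d}(\mc C_w).\]
Composing $\tau$ with the map $H^{2d-1}_Z(\mc B_w)\to H^{2d}_Z(\mc C_w)$ gives functionals $\tau_{\mc Q}$ on $H^{2d-1}_Z(\mc Q_w)$ and $\tau_{\mc T}$ on $H^{2d-1}_Z(\mc T_w)$.

\begin{proposition}\label{prop_Qperfect}
The sheaf $L$ is isomorphic to $\omega$, and the pairings $\mc Q_m\otimes\mc Q_{w-m}\to\mc Q_w$ are perfect with respect to $\tau_{\mc Q}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem_filt}, the maps $\mc F_w\to\mc Q_w$ and $\mc K_w\to\mc T_w$ become equivalences after applying $R\nu_*$. We obtain maps
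\[\alpha:Q_w\xleftarrow{\sim}R\nu_*\mc F_w\To R\nu_*\mc T_w,\qquad\beta:R\nu_*\mc T_w\xleftarrow{\sim}R\nu_*\mc K_w\To Q_w.\]
Regard $\mc T_w$ and its subsheaves $\mc F_w$ and $\mc K_w$ as modules over $S/p=\mc K_0\subseteq\mc T_0$. Then $\beta$ is $\mc O_Y$-linear. By (P2), the composition $\mc K_0\subseteq\mc T_0=\mc F_0\to\mc Q_0=S/p$ is the Frobenius. So $\alpha$ is linear as a map out of $\Fr_*Q_w$. Thus $c=\beta\alpha$ is an $\mc O_Y$-linear map $\Fr_*L\to L$.

The functional $(\tau_{\mc Q},\tau_{\mc T})$ kills the images of $H_Z^{2d-1}(\mc F_w)$ and $H_Z^{2d-1}(\mc K_w)$. That is,
\[\tau_{\mc Q}=-\tau_{\mc T}\circ\alpha,\qquad\tau_{\mc T}=-\tau_{\mc Q}\circ\beta,\]
and so $\tau_{\mc Q}\circ c=\tau_{\mc Q}$.

The $Q_m$ lie in degrees $\le d$ and $\dim Y=d-1$, so $H_Z^{2d}(\mc F_w\times\mc K_w)=0$ by Lemma \ref{lem_filt}. Hence $H^{2d-1}_Z(\mc B_w)\to H^{2d}_Z(\mc C_w)$ is onto, and $(\tau_{\mc Q},\tau_{\mc T})\ne0$. The second displayed relation then forces $\tau_{\mc Q}\ne0$. Now Proposition \ref{prop_frob} identifies $(L,\tau_{\mc Q})$ with $(\omega,t)$. Perfectness follows from \eqref{eq_serre} and Theorem \ref{thm_Q}(iii).
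\end{proof}

\begin{theorem}\label{thm_modv}
For every $i\in\Z$, the pairing $\mc C_i\otimes\mc C_{w-i}\to\mc C_w$ is perfect with respect to $\tau$.
\end{theorem}
\begin{proof}
For $\mc A=\mc F$ or $\mc K$, let $\mc J_{\mc A}\subseteq\mc C$ be the dg ideal $[\mc A\to\mc B]$. There are exact sequences
\[0\to\mc J_{\mc K}\to\mc C\to\mc F\to0,\qquad0\to\mc J_{\mc F}\to\mc C\to\mc K\to0.\]
The definition of the product on $\Eq(u,u')$ shows that $\mc J_{\mc K}\cdot\mc J_{\mc F}=0$. The induced pairings are the right action of $\mc K$ on $\mc J_{\mc K}$ and the left action of $\mc F$ on $\mc J_{\mc F}$. Moreover $\mc J_{\mc A}\to(\mc B/\mc A)[-1]$ is an $\mc A$-linear quasi-isomorphism. By Lemma \ref{lem_five} it is therefore enough to prove, for both choices of $\mc A$ and all $i$, that
\[\mc A_i\otimes(\mc B/\mc A)_{w-i}\To(\mc B/\mc A)_w\]
is perfect for the functional on $H_Z^{2d-1}((\mc B/\mc A)_w)$ induced by $\tau$.

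Write $\mathrm{Fil}$ for the filtration $F$ or $G$, as appropriate, so that $\mc A=\mathrm{Fil}^0\mc T$. The inclusion of the factor $\mc T$ in $\mc B$ gives an isomorphism $\mc T/\mathrm{Fil}^1\mc T\cong\mc B/\mc A$. Under it, our functional restricts to $\pm\tau_{\mc Q}$ on $\operatorname{gr}^0\mc T_w=\mc Q_w$. We prove by descending induction on $r$ that
\[\mathrm{Fil}^r\mc T_i\otimes\big(\mc T_{w-i}/\mathrm{Fil}^{1-r}\mc T_{w-i}\big)\To\mc T_w/\mathrm{Fil}^1\mc T_w\]
is perfect; the case $r=0$ is what we want.

For $r\gg0$ both factors are acyclic, by Lemma \ref{lem_filt}. For the inductive step, apply Lemma \ref{lem_five} to the subsheaf $\mathrm{Fil}^{r+1}\mc T_i$ of the first factor and the subsheaf $\operatorname{gr}^{-r}\mc T_{w-i}$ of the second, which pair to zero. One induced pairing is the case $r+1$. The other is $\operatorname{gr}^r\mc T_i\otimes\operatorname{gr}^{-r}\mc T_{w-i}\to\mc Q_w$, which is perfect by Lemma \ref{lem_filt}(i) and Proposition \ref{prop_Qperfect}.
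\end{proof}

\begin{corollary}\label{cor_modp}
For all $a,i\in\Z$, the cup product and $\tau$ induce an isomorphism
\[H^a(X,\Fp(i))\xrightarrow{\ \sim\ }H_Z^{2d+1-a}(X,\Fp(d-i))^*.\]
If $A=\Z_p$ then these groups are finite.
\end{corollary}
\begin{proof}
We show by induction on $i$ that $\mc M_i\otimes\mc D_{d-i}\to\mc D_d$ is perfect. For $i<0$ both factors are acyclic, by (S1) and Lemma \ref{lem_C}(i). For the inductive step, apply Lemma \ref{lem_five} to
\begin{gather*}
0\To\mc M_{i-p+1}\xrightarrow{\ v_1\ }\mc M_i\To(\mc M/v_1)_i\To0,\\
0\To(\mc M/v_1)_{w-i}\xrightarrow{v_1^{-1}}\mc D_{d-i}\xrightarrow{\ v_1\ }\mc D_{w-i}\To0.
\end{gather*}
The induced pairings are the case $i-p+1$ and the pairing of Theorem \ref{thm_modv}.

Since $A$ is Henselian, proper base change gives $H^a(X,\Fp(i))=H^a(Y,\iota^*\Fp(i))$. So the isomorphism follows from \eqref{eq_compare}. If $A=\Z_p$ then the groups $H^a(Y,Q_m)$ are finite. Hence so are the $H^a(\mc C_i)$, by Lemma \ref{lem_filt}, and then the $H^a(\mc M_i)$, by induction on $i$.
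\end{proof}

\section{Proper schemes over a complete local base}\label{sec_local}

It remains to construct a trace. We obtain it from the generic fibre, by pushing forward to a power series ring and comparing that ring with projective space.

\subsection{The trace}

\begin{lemma}\label{lem_van}
We have $H^a_Z(Y,\iota^*\Lambda(d))=0$ for $a\ge2d$. Consequently the map
\[H_Z^{2d+1}(X,j_!\Lambda(d))\To H_Z^{2d+1}(X,\Lambda(d))\]
is an isomorphism. If $A=\Z_p$, then so is the boundary map $H^{2d}(U,\Lambda(d))\to H^{2d+1}_Y(X,\Lambda(d))$.
\end{lemma}
\begin{proof}
For the vanishing we may assume that $n=1$. Let $\mc H^b$ be the Zariski cohomology sheaves of $R\nu_*\mc M_d$. By (S3), $\mc H^b=0$ for $b>d+1$.

Let $\Spec R\subseteq X$ be an affine open such that $(R/p)_{\rm red}$ is regular with $\Omega^d=0$. Then $R\Gamma((R/p)_{\rm red},\Fp(d))=0$ by (S4), and so $H^{d+1}(R_p^\wedge,\Fp(d))=0$ by (S3). In view of Lemma \ref{lem_Y}(iii), the sheaf $\mc H^{d+1}$ is supported on a closed subset of dimension $\le d-2$. Grothendieck's vanishing theorem now gives $H_Z^a(Y,\mc H^b)=0$ whenever $a+b\ge2d$.

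The second claim follows from the triangle $j_!\Lambda(d)\to\Lambda(d)\to\iota_*\iota^*\Lambda(d)$. If $A=\Z_p$ then $Z=Y$, and $H^a(X,\Lambda(d))=0$ for $a\ge2d$ by proper base change. This gives the last claim.
\end{proof}

\begin{lemma}\label{lem_compl}
Let $e\ge1$, let $P=\mathbb P^{e-1}_{\Z_p}$, and let $x$ be the origin of its special fibre. Put $X_0=\Spec\widehat{\mc O}_{P,x}$. Then $R\Gamma_x(P,\Lambda(e))\to R\Gamma_x(X_0,\Lambda(e))$ is an equivalence.
\end{lemma}
\begin{proof}
We may assume that $n=1$. Both $P$ and $X_0$ are admissible of dimension $e$. By Lemma \ref{lem_Y}(ii) and Nakayama's lemma, the cotangent complex of $X_0\otimes\Fp$ is the pullback of that of $P\otimes\Fp$. The local cohomology of a perfect complex is unchanged by completion. So the groups $H^*_x(\mc E_m)$ agree for the two schemes. By Lemmas \ref{lem_bok}, \ref{lem_filt}, and \ref{lem_C}, the same then holds in turn for $\mc Q_m$, for $\mc C_{e+p-1}$, and for $\mc D_e$. Now apply \eqref{eq_compare}.
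\end{proof}

\begin{proposition}\label{prop_trace}
There exists a surjection $\tr:H_Z^{2d+1}(X,\Lambda(d))\to\Lambda$.
\end{proposition}
\begin{proof}
If $A=\Z_p$ then Lemma \ref{lem_van} and (E2) provide an isomorphism.

Next consider $X_0=\Spec\Z_p[[z_1,\dots,z_{e-1}]]$, as in Lemma \ref{lem_compl}. Define its trace to be
\[H_x^{2e+1}(X_0,\Lambda(e))\cong H_x^{2e+1}(P,\Lambda(e))\To H^{2e+1}_{P\otimes\Fp}(P,\Lambda(e))\cong\Lambda.\]
Let $y_0$ be the origin of $U_0=X_0[1/p]$, and also of $P_{\Q_p}$. Its closure is $\{y_0,x\}$, so there is a boundary map $H^{2e}_{y_0}(U_0,\Lambda(e))\to H_x^{2e+1}(X_0,j_!\Lambda(e))$. We claim that the resulting map
\begin{equation}\label{eq_point}
H^{2e}_{y_0}(U_0,\Lambda(e))\To H_x^{2e+1}(X_0,j_!\Lambda(e))\xrightarrow{\ \tr\ }\Lambda
\end{equation}
is onto. Indeed, by naturality of boundary maps, its composition with the pullback from $H^{2e}_{y_0}(P_{\Q_p},\Lambda(e))$ is the map
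\[H^{2e}_{y_0}(P_{\Q_p},\Lambda(e))\To H^{2e}(P_{\Q_p},\Lambda(e))\cong\Lambda.\]
This is the Gysin map of a rational point, and is bijective.

In the general case we may replace $A$ by its image in $\Gamma(X,\mc O_X)$, which is a complete local domain of characteristic zero. By Cohen's theorem, $A$ is then finite over a subring $\Z_p[[z_1,\dots,z_{e-1}]]$. So we obtain a proper surjection $g:X\to X_0$ with $g^{-1}(x)=Z$ as sets. By the dimension formula its generic fibre has dimension $d-e$. Applying (E1) to $U\to U_0$ gives a trace $Rg_*\Lambda(d)[2d]\to\Lambda(e)[2e]$ on $U_0$. As $g$ is proper, $Rg_*$ commutes with $j_!$, and we obtain a commutative square
\[\begin{array}{ccc}
H^{2d}_{g^{-1}(y_0)}(U,\Lambda(d))&\To&H_Z^{2d+1}(X,j_!\Lambda(d))\\
\big\downarrow&&\big\downarrow\\
H^{2e}_{y_0}(U_0,\Lambda(e))&\To&H_x^{2e+1}(X_0,j_!\Lambda(e)).
\end{array}\]
Choose a closed point $y$ of $g^{-1}(y_0)$; its residue field $K$ is finite over $\Q_p$. By purity at $y_0$ and transitivity of the exceptional inverse image, the restriction of the left vertical arrow to $H^{2d}_y(U,\Lambda(d))$ is the corestriction $H^2(K,\mu_{p^n})\to H^2(\Q_p,\mu_{p^n})$. This is bijective. Since \eqref{eq_point} is onto, the right vertical arrow followed by the trace of $X_0$ is onto. We conclude by Lemma \ref{lem_van}.
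\end{proof}

\subsection{The duality theorem}
We can now establish Theorem \ref{intro_local}:

\begin{theorem}\label{thm_local}
Let $X$ be an admissible $A$-scheme. Then $\tr:H_Z^{2d+1}(X,\Lambda(d))\to\Lambda$ is an isomorphism, and the cup product induces isomorphisms
\[H^a(X,\Lambda(i))\xrightarrow{\ \sim\ }\Hom\big(H_Z^{2d+1-a}(X,\Lambda(d-i)),\Lambda\big)\]
for all $a,i\in\Z$. If $A=\Z_p$ then these groups are finite.
\end{theorem}
\begin{proof}
For a finite $\Lambda$-module $G$, put $G(i)=G\otimes^L_{\Z_p}\Z_p(i)$ and $G^\vee=\Hom(G,\Lambda)$. The cup product and the trace give maps
\[H^a(X,G(i))\To\Hom\big(H_Z^{2d+1-a}(X,G^\vee(d-i)),\Lambda\big).\]
As $\Lambda$ is self-injective, these are compatible with the long exact sequences in $G$. So it is enough to treat $G=\Fp$. In that case we have the map of Corollary \ref{cor_modp} for the functional
\[\tau:H^{2d+1}_Z(X,\Fp(d))\xrightarrow{p^{n-1}}H^{2d+1}_Z(X,\Lambda(d))\xrightarrow{\ \tr\ }\Lambda,\]
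which takes values in $p^{n-1}\Lambda\cong\Fp$. The composition of $\tau$ with reduction modulo $p$ is $p^{n-1}\tr$, which is non-zero by Proposition \ref{prop_trace}. So $\tau\ne0$, and the corollary gives both the duality and the finiteness. Finally, the case $a=i=0$ shows that $H_Z^{2d+1}(X,\Lambda(d))$ has order $p^n$, so $\tr$ is bijective.
\end{proof}

We record consequences for each of the two basic examples.

\begin{corollary}\label{cor_orth}
Let $X$ be an admissible $\Z_p$-scheme. Then the images of $H^a(X,\Lambda(i))$ in $H^a(U,\Lambda(i))$ and of $H^{2d-a}(X,\Lambda(d-i))$ in $H^{2d-a}(U,\Lambda(d-i))$ are exact annihilators for the pairing of {\rm(E2)}.
\end{corollary}
\begin{proof}
Let $\xi\in H^{2d-a}(U,\Lambda(d-i))$, and let $\delta\xi\in H_Y^{2d+1-a}(X,\Lambda(d-i))$ be its boundary. For $\eta\in H^a(X,\Lambda(i))$ we have $\delta(\eta|_U\cup\xi)=\pm\eta\cup\delta\xi$. By Lemma \ref{lem_van} and Theorem \ref{thm_local}, the class $\xi$ is orthogonal to every $\eta|_U$ if and only if $\delta\xi=0$. This happens exactly when $\xi$ extends to $X$.
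\end{proof}

\begin{corollary}
Let $(A,\mathfrak m)$ be a complete regular local ring of mixed characteristic $(0,p)$ and dimension $d$, with finite residue field. Then for all $a,i\in\Z$ there is an isomorphism
\[H^a(A[1/p],\mu_{p^n}^{\otimes i})\cong\Hom\big(H_{\mathfrak m}^{2d+1-a}(A,j_!\mu_{p^n}^{\otimes(d-i)}),\Lambda\big).\]
\end{corollary}
\begin{proof}
Both sides are periodic in $i$, so we may assume that $i>d$. Then $\Lambda(d-i)=j_!\mu_{p^n}^{\otimes(d-i)}$ by (S1). Also $R\Gamma_Y(\Spec A,\Lambda(i))=0$, by \eqref{eq_compare} and Lemma \ref{lem_C}(i). Apply Theorem \ref{thm_local} to $X=\Spec A$.
\end{proof}

\section{Proper schemes over the integers}

In this last section we combine Theorem \ref{thm_local} with classical duality away from $p$. For $f:X\to\Spec\Z$ proper and $\mc G\in D^b(X_{\text{\'et}},\Lambda)$, put
\[\widehat H^a_c(X,\mc G)=\widehat H^a_c(\Spec\Z,Rf_*\mc G),\qquad\widehat H^a_c(U,j^*\mc G)=\widehat H^a_c(X,j_!j^*\mc G).\]
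Here the groups of $\Spec\Z$ are the compactly supported cohomology groups of \cite[II.2]{ADT}, formed with Tate cohomology at the real place.

\begin{theorem}\label{thm_global}
Let $X$ be a regular, connected, $d$-dimensional scheme which is proper and flat over $\Z$. Then $\widehat H_c^{2d+1}(X,\Lambda(d))\cong\Lambda$, and for all $a,i\in\Z$ the cup product
\[H^a(X,\Lambda(i))\times\widehat H_c^{2d+1-a}(X,\Lambda(d-i))\To\Lambda\]
is a perfect pairing of finite groups.
\end{theorem}
\begin{proof}
\emph{Away from $p$.} Let $g:U\to\Spec\Z[1/p]$ be the structure map. By (E1) and Verdier duality, the constructible complexes $Rg_*\Lambda(i)$ and $Rg_*\Lambda(d-i)[2d-2]$ are dual with respect to $\mu_{p^n}$. Artin--Verdier duality for $\Z[1/p]$ \cite[II.3]{ADT} therefore gives perfect pairings of finite groups
\begin{equation}\label{eq_U}
H^a(U,\Lambda(i))\times\widehat H_c^{2d+1-a}(U,\Lambda(d-i))\To\widehat H_c^{2d+1}(U,\Lambda(d))\cong\Lambda.
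\end{equation}

\emph{The trace.} The scheme $X_{\Z_p}$ is a disjoint union of admissible $\Z_p$-schemes of dimension $d$. By \eqref{eq_compare}, the groups $H^*(Y,\iota^*\Lambda(i))$ and $H^*_Y(X,\Lambda(i))$ are unchanged if $X$ is replaced by $X_{\Z_p}$. In particular, Lemma \ref{lem_van} shows that $H^a(Y,\iota^*\Lambda(d))=0$ for $a\ge2d$. Hence
\[\widehat H_c^{2d+1}(X,\Lambda(d))\cong\widehat H_c^{2d+1}(U,\Lambda(d))\cong\Lambda.\]

\emph{At $p$.} Consider the composition
\[H^{2d}(X_{\Q_p},\Lambda(d))=H^{2d+1}_Y(X,j_!\Lambda(d))\xrightarrow{\ \sim\ }H_Y^{2d+1}(X,\Lambda(d))\To\widehat H_c^{2d+1}(X,\Lambda(d))\cong\Lambda.\]
It factors through $\widehat H_c^{2d+1}(U,\Lambda(d))$. By naturality with respect to the trace $Rg_*\Lambda(d)[2d-2]\to\mu_{p^n}$, it equals, up to sign, the trace of $X_{\Q_p}$ followed by the map
\[H^2(\Q_p,\mu_{p^n})\To\widehat H^3_c(\Z[1/p],\mu_{p^n})\cong\Lambda,\]
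and the latter is the invariant map. By (E2), the composition is bijective on the summand belonging to each connected component of $X_{\Z_p}$. So Theorem \ref{thm_local}, applied in weight $d-i$ to each component, gives perfect pairings of finite groups
\begin{equation}\label{eq_Y}
H^a_Y(X,\Lambda(i))\times H^{2d+1-a}(Y,\iota^*\Lambda(d-i))\To\widehat H_c^{2d+1}(X,\Lambda(d))\cong\Lambda.
\end{equation}

\emph{Gluing.} The product and the trace give a map from the long exact sequence
\[\cdots\To H^a_Y(X,\Lambda(i))\To H^a(X,\Lambda(i))\To H^a(U,\Lambda(i))\To\cdots\]
to the $\Lambda$-dual of the long exact $\widehat H^*_c$-sequence of the triangle
\[j_!\Lambda(d-i)\To\Lambda(d-i)\To\iota_*\iota^*\Lambda(d-i).\]
Indeed, this map factors through the long exact sequence obtained by applying $\Ext^*_X(-,\Lambda(d))$ to the triangle. It is an isomorphism on the outer terms by \eqref{eq_Y} and \eqref{eq_U}, and the five lemma completes the proof.
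\end{proof}

\end{document}
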